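\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\proofname}{\textup{\textbf{Proof}}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\LARGE\bf Spanning Trees and a Universality Theorem\\[.08in]
for Planar $\phi^4$ Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}
Give each edge $e$ of a finite connected graph $G$ a variable $x_e$. Loops and
multiple edges are permitted. As in Stanley \cite{St}, put
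$$ P_G=\sum_T\prod_{e\notin T}x_e,\qquad Q_G=\sum_T\prod_{e\in T}x_e, $$
summed over the spanning trees $T$ of $G$, and let $f_G(q)$ and $g_G(q)$ count
the points over $\fq$ at which $P_G\neq0$ and $Q_G\neq0$, respectively. If $G$
is a plane graph with dual $G^*$, then $f_G=g_{G^*}$. For example, $K_4$ is
self-dual, and both of its functions equal $q^2(q-1)(q^3-1)$.

Kontsevich conjectured in 1997 that $f_G(q)$ is always a polynomial in $q$. The
conjecture arose from integrals of $P_G^{-2}$ in quantum field theory, and these
involve only a narrow class of graphs. Write $b(G)$ for the number of
independent cycles. We call $G$ \emph{primitive} if it has exactly $2b(G)$
edges, while every proper subgraph $H$ with at least one edge has more than
$2b(H)$ edges. This is the condition for the integral to converge. We call $G$ a
\emph{$\phi^4$ graph} if all its degrees are at most four.

Stanley \cite{St} and Stembridge \cite{Ste} proved polynomiality in many cases.
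Belkale and Brosnan \cite{BB} then refuted the conjecture by a universality
theorem: once the polynomials $q^n-q$ are inverted, the functions $f_G$ span the
point counts of all schemes of finite type over $\zz$. Their argument uses large
graphs with an apex, and gives no control over planarity or primitivity. For
the graphs of physical interest, progress has come through examples. Doryn
\cite{Do} and Schnetz \cite{S1} found primitive $\phi^4$ counterexamples, and
Brown and Schnetz \cite{BS1} found a planar one governed by a K3 surface. Large
computations of $f_G(q)$ modulo $q^3$ followed \cite{BS2,S2}. The geometries
found for $\phi^4$ graphs are remarkably sparse (for instance, no modular form
of weight two appears), and it is suggested in \cite{BS2} that the counting
functions of these graphs are much more constrained than those of arbitrary
graphs.

We know of no earlier universality theorem for planar graphs or for primitive
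graphs. We prove one under all the above restrictions at once, together with a
bound on the width. The \emph{bandwidth} of a graph is the least $w$ for which
the vertices can be numbered $1,2,\dots$ so that adjacent vertices differ by at
most $w$. It is an upper bound for the path-width and the tree-width.

\begin{theorem}\label{thm:main}
There are a constant $c$ and a nonzero polynomial $\Delta\in\zz[q]$ with the
following property. For every scheme $X$ of finite type over $\zz$, of dimension
$d$, there are planar primitive $\phi^4$ graphs $G_1,\dots,G_r$ of bandwidth at
most $c(d+1)$, polynomials $a_1,\dots,a_r\in\zz[q]$, and an integer $j\geq0$
such that
\begin{equation}\label{eq:main}
\Delta(q)^j\,\#X(\fq)=\sum_{i=1}^r a_i(q)f_{G_i}(q)
\end{equation}
for all prime powers $q$.
\end{theorem}

It follows that every irreducible Galois representation in the cohomology of a
smooth projective variety over $\qq$ occurs, up to a Tate twist, for a
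\emph{single} planar primitive $\phi^4$ graph (Corollary~\ref{cor:gal}). For all
number fields and all curves, one absolute bound on the bandwidth suffices. By
contrast, Kontsevich's conjecture holds for graphs of vertex-width at most three
\cite{BS1}.

In Section~\ref{sec:id} we write $g_G(q)$ as the value at $t=0$ of a sum over
vectors in a quadratic space with $t^2$ elements. Identities between such sums
let us change a graph locally. In Section~\ref{sec:apex} we encode $X$ by graphs
with an apex. The strategy there, through incidence configurations, is that of
\cite{BB}; we give a separate argument because we need the width. The main new
steps are the removal of crossings in Section~\ref{sec:planar} and the passage
to primitive graphs in Sections~\ref{sec:tm} and~\ref{sec:prim}. For the latter
we show that a suitable linear combination of strips of triangles acts as though
the strip were cut in two. Strips can therefore be added across all small edge
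cuts without losing the count.

Several tools are borrowed. Counts on quadrics in dimension four were related to
$f_G$ in \cite{BSY}. Formulas for trivalent vertices and recurrences for zigzag
graphs appear in \cite{S1,BS1}. Crossover gadgets, and interpolation over
gadgets of varying length, are familiar from counting complexity (for
interpolation see e.g.\ \cite{JVW}).

\section{Some identities for null vectors.}\label{sec:id}
Let $k\geq3$ and $t=q^k$. On $V=\fq^k\times\fq^k$ take the quadratic form
$\nu(a,b)=a\cdot b$, and put $\ip vw=\nu(v+w)-\nu(v)-\nu(w)$. Call $v$
\emph{null} if $\nu(v)=0$; this includes $v=0$. Fix a nontrivial additive
character $\psi$ of $\fq$, and write
$$ Z(c)=\sum_{a\in\fq}\psi(ac),\qquad N(v)=Z(\nu(v)),\qquad
D(v)=t\,\delta_{v,0},\qquad \int_v=\frac1t\sum_{v\in V}. $$
Thus $Z(c)=q\,\delta_{c,0}$. The functions $Z,N,D$ are unchanged when their
argument is multiplied by a nonzero scalar. We have $N^2=qN$, $ND=qD$, $D^2=tD$,
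and
\begin{equation}\label{eq:Z}
\sum_{\lambda\in\fq}Z(a+\lambda b)=q+(Z(a)-1)Z(b).
\end{equation}
Completing the square shows that $\int_v\psi(a\nu(v)+\ip vw)$ equals
$\psi(-\nu(w)/a)$ for $a\neq0$. For $a=0$ it equals $D(w)$. Hence
\begin{equation}\label{eq:J}
J(w):=\int_vN(v)\psi(\ip vw)=N(w)-1+D(w).
\end{equation}

A \emph{diagram} is a graph $G$ in which each edge $e$ has a weight
$\omega_e\in\{1,N,D\}$. If no weights are mentioned, they are all $N$. The
\emph{value} of $G$ is
$$ [G]=\int\prod_{e=ij}\omega_e(p_i-p_j), $$
where each vertex $i$ carries a vector $p_i\in V$. One of these is fixed at $0$
(it does not matter which), and the others are integrated.

\begin{lemma}\label{lem:t}
For fixed $q$, the value of a diagram is a polynomial in $t$. If $G$ is connected
and all weights are $N$, then its constant term is $g_G(q)$.
\end{lemma}

\begin{proof}
Suppose that all weights are $N$, and write $p_i=(a_i,b_i)$. Let $\Lambda(x)$ be
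the Laplacian matrix of $G$ with edge weights $x_e\in\fq$, with the row and
column of the fixed vertex removed. Expanding each $N$ and summing first over
the $a_i$ gives
$$ [G]=\sum_x\int\psi\Big(\sum_{i,j}\Lambda(x)_{ij}\,a_i\cdot b_j\Big)
=\sum_x t^{\,\mathrm{corank}\,\Lambda(x)}. $$
By the Matrix-Tree Theorem $\det\Lambda=Q_G$. In a general diagram, an edge of
weight $1$ can be deleted, and an edge of weight $D$ can be contracted or, if it
is a loop, replaced by a factor $t$.
\end{proof}

Since we shall put $t=0$, we must never divide by $t$. Let $\cO$ be the local
ring of fractions $a(q,t)/b(q,t)$ of integer polynomials with $b(q,0)\neq0$. A
\emph{combination} always means a finite $\cO$-linear combination. An identity
with coefficients in $\cO$ is asserted for all but finitely many $q$ and, for
each such $q$, for all large $k$. By Lemma~\ref{lem:t} we may put $t=0$ in any
such identity among values of diagrams. The word ``bounded'' and the symbol
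$O(\cdot)$ refer to absolute constants.

Let $\cH$ be the space of complex functions on the null vectors. Let $\cL$ be the
subspace of \emph{homogeneous} functions, those with $\phi(su)=\phi(u)$ for all
$s\neq0$. For $\phi\in\cL$ and any $w\in V$ put
$\hat\phi(w)=\int_vN(v)\phi(v)\psi(\ip vw)$. Since $\nu(w-v)=\nu(w)-\ip vw$ for
null $v$, expanding the last factor gives
\begin{align}
\int_vN(v)\phi(v)Z(\ip vw)&=\hat\phi(0)+(q-1)\hat\phi(w),\label{eq:hatZ}\\
\int_vN(v)\phi(v)N(w-v)&=\hat\phi(0)+(N(w)-1)\hat\phi(w).\label{eq:hatN}
\end{align}
Write $*$ for convolution with respect to $\int$. The case $\phi=1$ of
(\ref{eq:hatN}) is
\begin{equation}\label{eq:NN}
N*N=q+t+(q-2)N+(q-1)D,
\end{equation}
which at $t=0$ is a form of an identity of Stembridge (see \cite[\S2]{St}). Next
let $u$ be null, and take $\phi(v)=N(v-u)=Z(\ip uv)$. Then
$\hat\phi(w)=\sum_\lambda J(w-\lambda u)$, and (\ref{eq:Z}) and (\ref{eq:hatN})
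give, for every $y\in V$,
\begin{multline}\label{eq:star}
\int_vN(v)N(v-u)N(v-y)=q^2-q+t+(q-1)D(u)\\
+(q-2)N(y)N(y-u)+Z(\ip uy)+(q-1)\sum_\lambda D(y-\lambda u).
\end{multline}

Finally, fix $y\in V$ and define an operator $K$ on $\cH$ by
$$ Kf(u)=\int_vN(y-u-v)N(v)f(v). $$
Let $\cR\subseteq\cH$ be spanned by $1$, $D$, and the functions
$$ A=N(y-u),\quad B=Z(\ip uy),\quad C=\sum_\lambda D(u-\lambda y),\quad
D_y=D(u-y). $$

\begin{lemma}\label{lem:table}
We have $K\cR\subseteq\cR$. More precisely:

\noindent{\rm(a)} If $\nu(y)\neq0$, then $C=D$, $D_y=0$, and
\begin{align*}
K1&=q+t+(q-2)A, & KA&=q^2-q+t+B+(q-1)D,\\
KB&=t-q+qA+B-D, & KD&=qA.
\end{align*}
{\rm(b)} If $\nu(y)=0$ and $y\neq0$, then $B=A$, $KD=qA$, and
\begin{align*}
K1&=q+t+(q-2)A+(q-1)D_y, & KD_y&=q^2,\\
KA&=q^2-q+t+(q-1)^2A+(q-1)C, & KC&=q^2+q(q-1)A.
\end{align*}
{\rm(c)} If $y=0$, then $\cR$ is spanned by $1$ and $D$, and
$$ K1=q^2-q+t+(q-1)D,\qquad KD=q^2. $$
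\end{lemma}

\begin{proof}
The formulas for $K1$ are (\ref{eq:NN}). Those for $KA$ are (\ref{eq:star}),
after the substitution $v\mapsto y-v$. Those for $KC$, $KD$, $KD_y$ are
immediate. In (a) we have $\hat B(w)=\sum_\lambda J(w+\lambda y)$, so that
$\hat B(0)=t$ and $\hat B(y-u)=q-B+D$. Since $AB=AD=0$ in this case,
(\ref{eq:hatN}) gives $KB$.
\end{proof}

\section{Graphs with an apex.}\label{sec:apex}
Let $H^+$ be the graph $H$ with a new vertex joined to all the others. Fixing
this vertex at $0$ gives
\begin{equation}\label{eq:apex}
[H^+]=\int\prod_{i\in V(H)}N(p_i)\prod_{ij\in E(H)}Z(\ip{p_i}{p_j}).
\end{equation}
Say that $H$ has \emph{separation} at most $w$ if its vertices can be ordered so
that, for each $i$, at most $w$ of the first $i$ vertices have a neighbor among
the remaining ones.

\begin{proposition}\label{prop:apex}
If $X$ has dimension $d$, then $\#X(\fq)$ is a combination of values $[H^+]$,
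where each $H$ has separation at most $d+O(1)$.
\end{proposition}

\begin{proof}
The function field of an integral scheme of finite type over $\zz$ and of
dimension at most $d$ is generated over its prime field by $d+1$ elements. Such
a scheme therefore has a dense open subscheme that is closed in
$\mathbb{A}_\zz^{d+2}$. By Noetherian induction we may assume that $X$ is given
by equations $F^+=F^-$ in $d+2$ variables, where $F^\pm$ have nonnegative
integer coefficients.

We encode these equations by von Staudt's constructions, as a list of points and
lines of the projective plane with prescribed incidences and nonincidences.
Begin with four points in general position and their six lines. These have
$\#\mathrm{PGL}(3,q)$ realizations. Each realization fixes coordinates in which
the four points are $(0,0)$, $(1,1)$, and the infinite points of the two axes.
Represent the number $a$ by $(a,a)$. For each variable add a point on the
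diagonal and not on the line at infinity. Horizontal and vertical lines take us
from $(a,a)$ and $(b,b)$ to $(a,b)$ and back. The vertical through $(a,a)$ meets
the line through $(0,0)$ and $(1,b)$ at $(a,ab)$. It meets the parallel to the
diagonal through $(0,b)$ at $(a,a+b)$. Each step joins two distinct points or
intersects two distinct lines, so its result is unique. In this way compute
$F^+$ and $F^-$, one monomial at a time, and require $(F^+,F^-)$ to lie on the
diagonal. Do this for each equation in turn.

The resulting configuration has $\#\mathrm{PGL}(3,q)\cdot\#X(\fq)$ realizations.
At any stage only $d+O(1)$ of the elements already built are needed later.
Each element is nonincident, in all realizations, with a fixed one of the first
ten elements. We add these nonincidences to the list; they will force all
coordinate vectors to be nonzero.

In a combination of the integrals (\ref{eq:apex}) we can require two null
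vectors to be orthogonal, by a factor $Z$, or nonorthogonal, by a factor $q-Z$.
Take six null vectors $y_1,y_2,y_3,y_1',y_2',y_3'$. Require
$\ip{y_i}{y_i'}\neq0$, and require all other pairs to be orthogonal. There are
$(q^k-1)(q^{k-1}+1)$ choices for $y_1$, and then $(q-1)q^{2k-2}$ for $y_1'$.
Continuing in the orthogonal complement, we find that the number of such frames,
divided by $t^6$, is
$$ \Theta=\prod_{i=0}^2(tq^{-i}-1)(tq^{-i-1}+1)(q-1)q^{-2i-2}, $$
a unit of $\cO$. For each point of the configuration take a null vector $p$
orthogonal to $y_1,y_2,y_3$. By (\ref{eq:J}),
\begin{multline*}
\int_zN(z)\big(Z(\ip zp)-1\big)\prod_iZ(\ip z{y_i})\\
=q^3(q-1)^2+(q-1)\sum_{\lambda\in\fq^3}D\Big(p-\sum_i\lambda_iy_i\Big).
\end{multline*}
So with one auxiliary vertex $z$ we can turn the integral over $p$ into a sum
over the span of the $y_i$. Treat the lines in the same way, using the $y_i'$.
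The two spans are dual under $\ip{\,}{\,}$, so we can impose all the incidences
and nonincidences. We obtain a combination of values $[H^+]$ equal to
$\Theta\cdot\#\mathrm{PGL}(3,q)\cdot\#X(\fq)$ times powers of $q$ and $q-1$. For
the bound on the separation, list the frame first and then the elements in order
of construction, each followed by its auxiliary vertex.
\end{proof}

\section{Planar graphs.}\label{sec:planar}
A \emph{gadget} is a diagram drawn without crossings in a disc, with certain
vertices, its \emph{terminals}, on the boundary. Integrating over the other
vertices gives a function of the terminal vectors $p_1,\dots,p_n$, listed in
cyclic order. Call a combination of such functions \emph{planar}. Pasting discs
together and integrating over interior vertices preserves planarity. By adding
edges of weight $1$ we may assume that all gadgets are connected.

\begin{lemma}\label{lem:gadgets}
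Put $u=p_2-p_1$. The following functions are planar:
\begin{enumerate}
\item[\rm(a)] $N(u)\sum_\lambda D(p_3-p_1-\lambda u)$, where $\lambda$ runs over
$\fq$ with any subset of $\{0,1\}$ removed;
\item[\rm(b)] $N(u)Z(\ip u{p_3-p_1})$;
\item[\rm(c)] $N(u)D(p_3-p_1)\sum_{\lambda\neq0}D(p_4-p_1-\lambda u)$;
\item[\rm(d)] $N(u)\sum_{\lambda\neq0}D(p_4-p_3-\lambda u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=p_3-p_1$. Edges along the sides of the triangle $p_1p_2p_3$ can always be
added, so (\ref{eq:star}) shows that
$$ N(u)\Big(Z(\ip uy)+(q-1)\sum_\lambda D(y-\lambda u)\Big) $$
is planar. Multiplying by $N(y)$ turns the first term into the planar function
$N(u)N(y)N(y-u)$, and multiplies the second by $q$. Hence the second term is
planar, and so is the first. The summands $\lambda=0,1$ are planar by
themselves. This proves (a) and (b).

For (c), let
$E_{\lambda\mu}=N(u)D(p_3-p_1-\lambda u)D(p_4-p_1-\mu u)$. Use (a), with
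$\lambda\neq0$, to put $p_3$ on the line $p_1p_2$, and again to put $p_4$ on the
line $p_1p_3$. This gives $q\sum_{\lambda\neq0}\sum_\mu E_{\lambda\mu}$.
Alternatively, use (a) to make an interior vertex $z=p_1+\kappa u$, where
$\kappa\neq0,1$. Then put $p_3$ on the line $p_2z$ and $p_4$ on the line $p_1z$.
This gives $q^2(q-2)\sum_{\lambda,\mu}E_{\lambda\mu}$. Hence
$\sum_\mu E_{0\mu}$ is planar. Now subtract
$E_{00}=N(u)D(p_3-p_4)D(p_4-p_1)$.

For (d), take interior vertices $z,z'$ and the four nonoverlapping triangles
$p_1p_2z$, $p_2p_3z$, $p_1zz'$, $p_3p_4z'$. In the first, make
$z=p_1+\kappa u$ with $\kappa\neq0,1$. Put $w=p_4-p_3$. By (b), the last two
triangles can supply $Z(\ip u{z'-p_1})-1$ and $N(w)(Z(\ip w{z'-p_3})-1)$. The
integral of their product over $z'$ is
$$ N(w)\sum_{a,b\neq0}\psi(a\ip u{p_3-p_1})D(au+bw)
=q(\zeta-1)\sum_{\lambda\neq0}D(w-\lambda u), $$
where $\zeta=Z(\ip u{p_3-p_1})=Z(\ip u{p_3-p_2})$. By (b) again, the triangle
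$p_2p_3z$ can supply $\zeta/(q-1)-1$. This is the reciprocal of $\zeta-1$,
because $\zeta\in\{0,q\}$.
\end{proof}

Parts (c) and (d) move a null vector past another vertex at the cost of
rescaling it. The integrand of (\ref{eq:apex}) does not see such rescalings.

\begin{proposition}\label{prop:planar}
If $H$ has separation at most $w$, then $[H^+]$ is a combination of values of
connected plane diagrams of bounded degree and bandwidth $O(w+1)$.
\end{proposition}

\begin{proof}
We build a planar function of a row of terminals $(o,p_1,\dots,p_n)$, starting
from the row $(o)$. It always has the form $\Phi(p_1-o,\dots,p_n-o)$, where
$\Phi$ is supported on null vectors and homogeneous in each argument. We can
insert a new terminal $p$ next to $o$, with the factor $N(p-o)$. We can
integrate out any $p_i$. We can also multiply by $N(p_i-p_{i+1})$, which equals
$Z(\ip{p_i-o}{p_{i+1}-o})$ on the support.

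We claim that we can interchange $p_i$ and $p_{i+1}$ as well. Attached to
consecutive terminals, the functions (c) and (d) make the replacements
$$ (a,\,a+u)\to(a+\lambda u,\,a),\qquad
(a,\,a+u,\,b)\to(a,\,b+\lambda u,\,b), $$
summed over $\lambda\neq0$. Their mirror images are also available. Use (c) to
move $o$ to the right until it is just before $p_i=o+u$. Duplicate $o$ by an edge
of weight $D$, and move the copy past $p_i$ and $p_{i+1}$. Then (d), the mirror
image of (c), and (d) again give, up to rescalings of $u$,
\begin{multline*}
(o,\,o+u,\,p_{i+1},\,o)\to(o,\,p_{i+1}+u,\,p_{i+1},\,o)\\
\to(o,\,p_{i+1},\,p_{i+1}+u,\,o)\to(o,\,p_{i+1},\,o+u,\,o).
\end{multline*}
Integrate out the copy of $o$, and move $o$ back to the left end. By homogeneity
each use of (c) or (d) contributes only a factor $q(q-1)$. This proves the
claim.

Now introduce the vertices of $H$ in order. Insert the edges from each new vertex
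to the earlier ones, and integrate a vertex out as soon as all its edges are
present. This produces (\ref{eq:apex}), and the row never has more than $w+3$
terms. After each step copy the whole row to new vertices by edges of weight $D$.
Every diagram in the resulting combination then has bounded degree. It consists
of layers of $O(w+1)$ vertices, with edges only within a layer or between
consecutive layers.
\end{proof}

\section{Four-regular graphs.}\label{sec:four}
We now pass to dual graphs. For a connected plane diagram $G$, the value $[G^*]$
is an integral with one vector for each \emph{face} of $G$, in which each edge
contributes its weight evaluated at the difference of its two sides. When all
weights are $N$, the constant term of $[G^*]$ is $f_G(q)$.

Call a passage from $G$ to $G'$ \emph{local} if some map $V(G')\to V(G)$ has
fibers of bounded size and sends adjacent vertices to vertices at bounded
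distance. A local passage multiplies the bandwidth by at most a constant.

\begin{proposition}\label{prop:four}
The value of a connected plane diagram of bounded degree and bandwidth $w\geq1$
is a combination of values $[\Gamma^*]$, where each $\Gamma$ is a connected
loopless $4$-regular plane graph of bandwidth $O(w)$ with all weights $N$.
\end{proposition}

\begin{proof}
We proceed in four steps, each of them local.

\emph{Step 1}: cubic graphs. Solve (\ref{eq:NN}) for the constant function, and
use the result to eliminate the edges of weight $1$. Subdivide every edge twice,
giving the new pieces weight $D$, so that all faces have length at least three.
Let $G$ be the dual graph. Call an edge of weight $1$ \emph{free}. Contracting a
free edge that is not a loop does not change $[G^*]$. We may therefore replace
each vertex of degree at least four by a path of cubic vertices joined by free
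edges, attaching the old edges in their cyclic order. Each vertex now meets at
most two free edges. The step is local because consecutive edges at a vertex of
$G$ correspond to adjacent edges of the subdivided diagram.

\emph{Step 2}: removal of the free edges. Consider a vertex with two free edges.
After a translation the faces around it carry vectors $0,u,y$, where the third
edge separates $0$ from $u$. Thus we may assume that $u$ is null. Put
$\varepsilon=(1-N(y)/q)(1-N(y-u)/q)$. By Lemma~\ref{lem:table}(a),
$$ \varepsilon\cdot(K^2A-KA)(u)=\varepsilon\cdot(c_0-qD(u)), $$
where $c_0=(q^2-q+t)(q+t-1)+t-q\equiv q^2(q-2)\pmod t$. Hence $c_0-qD$ has an
inverse in $\cO+\cO D$, and
$$ 1=(1-\varepsilon)+\varepsilon\cdot(c_0-qD(u))^{-1}(K^2A-KA)(u). $$
Insert this identity at each such vertex and expand. Every term of
$1-\varepsilon$ puts a weight $N$ on one of the two free edges. The factor $KA$
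replaces the vertex by a triangle. The factor
$$ K^2A(u)=\int_z\int_{z'}N(z-u)N(z-y)N(z-z')N(z')N(z'-y) $$
replaces it by four vertices, at which the faces $\{u,y,z\}$, $\{z,y,z'\}$,
$\{z',y,0\}$, $\{0,u,z,z'\}$ meet. The two formerly free edges end at the first
and third of these. So in every term the remaining free edges are disjoint and
have cubic ends. Contract them. All degrees are now $3$ or $4$, and all weights
are $N$ or $D$.

\emph{Step 3}: removal of the cubic vertices. There is an even number of them.
They can be paired by edge-disjoint paths, using those edges of a spanning tree
that have an odd number of cubic vertices on each side. Beside each path draw a
curve joining its two ends. Do this in general position, with a bounded number
of crossings near each vertex and none elsewhere, and make each crossing a
vertex. The new graph is $4$-regular. It can be built from the old one by
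subdividing edges, adding pendant edges, and adding edges that split a face in
two. Give the new edge weight $N$ in the first two cases and weight $D$ in the
third. The value is multiplied by $q$, $q$, and $1$, respectively.

\emph{Step 4}: removal of the weights $D$. Replace an edge by a chain of $j$
triple edges alternating with $j+1$ single edges, all of weight $N$. This has the
effect of the weight $q^jN\cdot(N*N*N)^j$. By (\ref{eq:NN}), on null vectors we
have $N*N*N=c_1+(q-1)(q-2)D$, where $c_1\equiv q^2(q-1)\pmod t$. Since $D^2=tD$,
reduction modulo $t$ shows that the weights for $j=1$ and $j=2$ form a basis of
$\cO N+\cO D$. Expand the weight of every edge in this basis. The resulting
graphs are $4$-regular and have no loops.
\end{proof}

\section{A transfer matrix.}\label{sec:tm}
We return to the operator $K$, which depends on a vector $y$. In the next
section it will be the transfer matrix of a strip of triangles. Put
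$$ \chi(\xi)=\xi^2-q(q-1)\xi-q^2(q-1). $$
Its discriminant $q^2((q+1)^2-4)$ is not a square, so $\chi$ is irreducible over
$\qq$ for every $q\geq2$. One of its roots exceeds $q(q-1)$.

\begin{lemma}\label{lem:alg}
There is a nonzero $h\in\zz[q][\xi]$, divisible by neither $\chi(\xi)$ nor
$\chi(-\xi)$, such that $h(K)\cH\subseteq\cR$ for all $q$, $k$, and $y$.
\end{lemma}

\begin{proof}
Write $m=\nu(y)$, $x=y-u$, and $\alpha=\nu(x)$, where $u$ is the null variable.
We find a polynomial for $m\neq0$ and one for $m=0$, and take their product.

\emph{Step 1}: some operators on $\cL$. Let $F\phi$ be the restriction of
$\hat\phi$ to null vectors. Let $\pi$ be multiplication by $B/q$, the indicator
of $\ip uy=0$. Put $F_1=\pi F\pi$ and
$$ \rho\phi(u)=\sum_{\lambda\neq0}N(y-\lambda u)\phi(y-\lambda u). $$
By (\ref{eq:J}) and (\ref{eq:hatZ}),
$$ F^2\phi(u)=\int_vN(v)\phi(v)J(u+v)=(q-1)F\phi(u)+q\phi(u). $$
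In the same way, if $\ip uy=0$ then
\begin{equation}\label{eq:F1}
F_1^2\phi(u)=\frac1q\int_vN(v)\,(\pi\phi)(v)\sum_{a\in\fq}J(u+v+ay),
\end{equation}
and here $\nu(u+v+ay)=\ip uv+a^2m$.

Suppose that $m\neq0$. Then $\sum_{s\neq0}\sum_a(Z(s\ip uv+a^2m)-1)=0$. Averaging
over the multiples $sv$ of $v$, we see that only the part $D$ of $J$ contributes
to (\ref{eq:F1}), and only for $a=0$. Thus $F_1^2=\pi$. Moreover
$\rho=q(1-\pi)r$, where $r$ is induced by the reflection
$u\mapsto u-\ip uy\,y/m$. This involution commutes with $F$ and $\pi$.

Suppose that $m=0$. Let $\tau\phi(u)$ be $\sum_a\phi(u+ay)$ if $\ip uy=0$, and
$0$ otherwise. Then $\tau^2=q\tau$ and $\rho=q(\tau-\pi)$, while (\ref{eq:F1})
gives $F_1^2=(q-1)F_1+\tau$. So $F_1$ satisfies a monic equation of degree four.

In either case every word in $F,\pi,\rho$ reduces to a $\zz[q]$-linear
combination of finitely many fixed words. These are $1$, $F$, and
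$F^a\pi F_1^bF^{a'}$ with $a,a'\leq1$ and $b\leq3$, together with their products
by $r$ if $m\neq0$. The coefficients depend only on the word and on whether
$m=0$.

\emph{Step 2}: an invariant subspace. Define four maps $\cL\to\cH$ by
$$ L_1\phi=\phi(u),\quad L_2\phi=\hat\phi(x),\quad L_3\phi=N(x)\phi(x),\quad
L_4\phi=N(x)\phi(u). $$
Put $\theta=q\pi-1$. Let $\kappa$ be multiplication by the function $\rho1$, so
that $\kappa=q(1-\pi)$ if $m\neq0$ and $\kappa=q(q-1)\pi$ if $m=0$. We claim
that, modulo $\cR$,
\begin{equation}\label{eq:matrix}
\begin{aligned}
KL_1&\equiv L_3F-L_2, & KL_3&\equiv L_1F\kappa,\\
KL_2&\equiv qL_1F-L_2\theta+L_3(F+1)\theta-L_4F,\quad & KL_4&\equiv L_1F\rho.
\end{aligned}
\end{equation}
The formula for $KL_1$ is (\ref{eq:hatN}). For any $f\in\cH$, the substitution
$v\mapsto y-v$ gives
\begin{equation}\label{eq:KAf}
K(Af)(u)=\int_vN(v)N(y-v)f(y-v)Z(\ip uv).
\end{equation}
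Averaging over the multiples of $v$ and using (\ref{eq:hatZ}) gives the formulas
for $KL_3$ and $KL_4$. For the last formula, put $\beta=\ip xv$ and
$\gamma=\ip yv$. By (\ref{eq:J}),
$$ KL_2\phi(u)=\int_vN(v)\phi(v)\sum_a\psi(a\alpha+\gamma)J(ax+v). $$
The term $a=0$ is constant. In the others replace $v$ by $-\lambda av$ and sum
over $\lambda\neq0$. We find that $(q-1)KL_2\phi$ is congruent to
$$ \int_vN(v)\phi(v)\sum_{\lambda\neq0}\big(Z(\alpha-\lambda\gamma)-1\big)
\big(Z(\alpha-\lambda\beta)-1+D(x-\lambda v)\big). $$
The terms containing $D$ give $(q-1)L_3\theta\phi$. In the rest we may include
$\lambda=0$, which adds an element of $\cR$. Expanding both factors and using
(\ref{eq:Z}), we get
\begin{align*}
&\sum_\lambda\big(Z(\alpha-\lambda\gamma)-1\big)\big(Z(\alpha-\lambda\beta)-1\big)
=\sum_{s\neq0}\big(Z((1+s)\alpha)-1\big)Z(\gamma+s\beta)\\
&\qquad=(q-A)Z(\gamma-\beta)+(A-1)\big(q-Z(\gamma)+(Z(\gamma)-1)Z(\beta)\big).
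\end{align*}
Now $\gamma-\beta=\ip uv$, and $(Z(\gamma)-1)\phi(v)=\theta\phi(v)$. So by
(\ref{eq:hatZ}) the integral of this part is congruent to
$(q-1)(qL_1F-L_4F+L_3F\theta-L_2\theta)\phi$. This proves (\ref{eq:matrix}).

Hence $\cW=\cR+\sum_iL_i\cL$ is invariant under $K$. By Step 1, the powers of the
$4\times4$ matrix of operators in (\ref{eq:matrix}) satisfy a linear relation
over $\zz[q]$ that depends only on whether $m=0$. So some nonzero
$h_0\in\zz[q][\xi]$ satisfies $h_0(K)\cW\subseteq\cR$.

\emph{Step 3}: we show that $K(K^2-q^2)\cH\subseteq\cW$. By (\ref{eq:KAf}) we
have $K(A\cH)\subseteq\cL\subseteq\cW$. So it suffices to consider the functions
$f(u)=D(u-u')$, where $u'$ is null and $x'=y-u'$ has $\alpha'=\nu(x')\neq0$. For
these,
\begin{align*}
q^{-1}K^2f(u)&=\sum_{a,b}\psi(a\alpha+b\alpha')J(ax+bx')\\
&=\mbox{constant}+qJ(\alpha'x-\alpha x')-\sum_\lambda J(x+\lambda x'),
\end{align*}
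as we see by putting $b=\lambda a$ when $a\neq0$. The last sum is $L_2\phi$ for
$\phi(v)=Z(\ip v{x'})$. Also $\nu(\alpha'x-\alpha x')=-\alpha\alpha'\ip u{u'}$.
If $\alpha\neq0$ and $\alpha'x=\alpha x'$, then applying $\nu$ shows that
$\alpha=\alpha'$ and $x=x'$. Hence
$$ J(\alpha'x-\alpha x')=Z(\ip u{u'})-1+f(u)\qquad\mbox{when }\alpha\neq0. $$
The functions supported on $\alpha=0$ form $A\cH$. So
$(K^2-q^2)f\in\cW+A\cH$, as required.

\emph{Step 4}: the factors $\chi(\pm\xi)$. We have shown that
$h=\xi(\xi^2-q^2)h_0$ satisfies $h(K)\cH\subseteq\cR$. The matrix of $K$ is
rational and symmetric, so $K$ acts on $\cR^\perp\cong\cH/\cR$ with a rational
characteristic polynomial. Extend $f\in\cR^\perp$ by zero to $V$. Then $f$ has
sum zero, and $Kf(u)=q\,(N*f)(y-u)$. Convolution with $N$ multiplies the
character $\psi(\ip{\cdot}{w})$ by $J(w)$, and $|J(w)|\leq q-1$ for $w\neq0$. So
the eigenvalues of $K$ on $\cR^\perp$ have absolute value at most $q(q-1)$. Since
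$\chi$ is irreducible and has a larger root, $\chi(K)$ and $\chi(-K)$ are
invertible on $\cH/\cR$. We may therefore cancel any factors $\chi(\pm\xi)$ from
$h$.
\end{proof}

Define the kernels $K_j(u,v)$, for null $u$ and $v$, by
$K^jf(u)=\int_vK_j(u,v)N(v)f(v)$.

\begin{theorem}\label{thm:cut}
There are $b_j\in\cO$, indexed by finitely many even integers $j\geq4$, such that
for all $y$ and all null $u,v$ we have
$$ \sum_jb_jK_j(u,v)=D(y)M(u,v). $$
Here $M$ is a combination of $1$, $D(u)$, $D(v)$, $D(u)D(v)$ whose coefficients
modulo $t$ are given by
\begin{equation}\label{eq:M}
M(u,v)\equiv\frac{D(u)+D(v)}q-\frac{q-1}{q^2}D(u)D(v).
\end{equation}
\end{theorem}

\begin{proof}
The matrix in Lemma~\ref{lem:table}(c) has characteristic polynomial
$\chi_0=\chi-t\xi$. The $5\times5$ matrix in (b) has characteristic polynomial
$\xi\chi_1$, where
\begin{align}
\chi_1&=\det\begin{bmatrix}
\xi^2-(q+t)\xi-q^2(q-1) & -(q-2)\xi\\
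-(q^2-q+t)\xi-q^2(q-1) & \xi^2-(q-1)^2\xi-q(q-1)^2\end{bmatrix}\nonumber\\
&=\chi_0\cdot\big(\xi^2-\xi-q(q-1)^2\big)+t(q-1)(q-2)\xi^2.\label{eq:chi1}
\end{align}
Let $\chi_2$ be the characteristic polynomial of the matrix in (a). At $t=0$ this
matrix, divided by $q^2$, tends to a nilpotent matrix as $q\to\infty$. So the
roots of $\chi_2$ at $t=0$ are $o(q^2)$, and $\chi_2$ is prime to
$\chi(\pm\xi)$ modulo $t$. The same holds for $\xi^2-\xi-q(q-1)^2$.

Put $h_1=\xi^2h\chi_1\chi_2$ and $h_2(\xi)=h_1(\xi)h_1(-\xi)$. By
Lemma~\ref{lem:alg} and the Cayley--Hamilton theorem, $h_2(K)=0$ when $y\neq0$.
When $y=0$ it vanishes on $\cR^\perp$, and its action on $\cR$ depends only on
its image in $\cO[\xi]/(\chi_0)$. This ring is local, because $\chi$ is
irreducible. By (\ref{eq:chi1}) the image of $\chi_1(\xi)$ is $t$ times a unit.
All the other factors of $h_2$ are prime to $\chi$ modulo $t$, so they are units.
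Thus the image of $h_2$ is $t\omega$ for a unit $\omega$. The ring is generated
by $\xi^2$, since the coefficient of $\xi$ in $\chi_0$ is a unit. So we can
multiply $h_2$ by an even polynomial representing $\omega^{-1}$. We obtain an
even polynomial $\sum b_j\xi^j$, divisible by $\xi^4$, such that
$$ \sum_jb_jK^j=D(y)\,\Pi, $$
where $\Pi$ is the orthogonal projection onto the span of $1$ and $D$.

The coefficients of the kernel $M$ of $\Pi$ form the inverse of the Gram matrix
of $1$ and $D$ for the pairing $\int_vN(v)f(v)f'(v)$. This Gram matrix is
$$ \begin{bmatrix}q-1+t&q\\ q&qt\end{bmatrix}. $$
It is invertible over $\cO$, and inverting it at $t=0$ gives (\ref{eq:M}).
\end{proof}

\section{Primitive graphs.}\label{sec:prim}
For even $j\geq4$, the \emph{strip of length $j$} has vertices
$z_1,\dots,z_{j+1}$ and edges $z_iz_{i+1}$ and $z_iz_{i+2}$. Draw it as a row of
$j-1$ triangles, with the odd vertices along one side and the even vertices along
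the other. Give the $i$th triangle the vector $u_i$. Give the faces along the odd
and even sides the vectors $y$ and $0$, and give the faces beyond the end edges
$z_1z_2$ and $z_jz_{j+1}$ null vectors $u_0$ and $u_j$. The edges of the strip
then contribute
\begin{equation}\label{eq:strip}
\int\prod_{i=1}^jN(u_i-u_{i-1})\prod_{i\ \mathrm{odd}}N(u_i-y)
\prod_{\substack{i\ \mathrm{even}\\ 0<i<j}}N(u_i)=K_j(u_0,u_j),
\end{equation}
where we integrate over $u_1,\dots,u_{j-1}$. To see the equality, replace $u_i$
by $y-u_i$ for odd $i$.

Let $\Gamma$ be a connected loopless $4$-regular plane graph. We define a
\emph{reinforcement} $\tilde\Gamma$ of $\Gamma$ as follows. Subdivide each edge
by four new vertices, two near each end. If $e_1,\dots,e_4$ are the edges at a
vertex $v$ in counterclockwise order (indices modulo $4$), let $a_i$ and $a_i'$
be the first and second new vertices on $e_i$, counting from $v$. In the corner
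between $e_i$ and $e_{i+1}$ draw a strip $S_{v,i}$ of any even length $j\geq4$,
with $z_1=a_i$ and $z_{j+1}=a'_{i+1}$, and with its odd side facing $v$. Now all
vertices have degree four, except that $z_2$ and $z_j$ have degree three in each
strip. On each side of each edge $e$ of $\Gamma$, two strips end on $e$. Join
their cubic vertices nearest to $e$ by an edge running beside $e$, which we call
a \emph{link}. The result $\tilde\Gamma$ is a simple $4$-regular plane graph.

\begin{lemma}\label{lem:prim}
For every reinforcement $\tilde\Gamma$ and every vertex $v_0$, the graph
$\tilde\Gamma-v_0$ is a planar primitive $\phi^4$ graph.
\end{lemma}

\begin{proof}
Call a graph with even degrees \emph{tight} if every edge cut with at most four
edges has as one side a single vertex of degree four. All cuts are even, so the
other cuts have at least six edges. It suffices to show that $\tilde\Gamma$ is
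tight (compare \cite{S3}). Indeed, $\tilde\Gamma-v_0$ is then connected, and if
it has $n$ vertices it has $2n-2$ edges. Any proper subgraph with $s\geq2$
vertices has at most $2s-3$ edges. These are the conditions for primitivity.

First contract each strip $S_{v,i}$ to a vertex $w_{v,i}$ of degree six. Each $v$
is now the hub of a wheel with rim $w_{v,1},\dots,w_{v,4}$. Along $e_i$ three
edges run to the wheel at the other end. Two of them start at $w_{v,i-1}$ and one
at $w_{v,i}$. Color the two sides of a cut with at most four edges. If no wheel
had both colors, the size of the cut would be three times that of a cut of
$\Gamma$, and so at least six. A wheel with both colors contains at least three
edges of the cut. So there is exactly one such wheel, say at $v$, and at most one
edge of the cut lies outside it. It follows that $w_{v,i-1}$ has the color $c_i$
of the wheel at the other end of $e_i$. If the $c_i$ were not all equal, then
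$c_i\neq c_{i+1}$ for two values of $i$, and for both of them the edge from
$w_{v,i}$ along $e_i$ would be cut. So the $c_i$ are equal. Adjacent wheels away
from $v$ also have the same color. Since $\Gamma$ is connected, $v$ is alone on
its side, and the contracted graph is tight.

Now restore the strips one at a time. Suppose that $\Gamma'$ contains the strip
$S$ and that $\Gamma'/S$ is tight. We need only consider a cut of $\Gamma'$ with
at most four edges that divides $S$. Six edges leave $S$. Choose the side $U$ so
that $\ell\leq3$ of them start in $U\cap S$. Let $s=\#(U\cap S)$, and let $i$
edges of $S$ be cut. If $s=1$, then $i+\ell=4$ and $\ell\leq2$. If $s\geq2$, then
$U\cap S$ spans at most $2s-3$ edges, since $S$ is outerplanar; so
$i+\ell\geq6$. In both cases $i\geq\ell$, so at most four edges leave
$U\setminus S$. Hence $U\setminus S$ is empty or is a single vertex $v$ of
degree four. If it is empty, then $i+\ell\leq4$ and $U$ is a single vertex, as
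desired. Otherwise $v$ has at least $(i+\ell)/2$ edges to $U\cap S$. For $s=1$
this contradicts the simplicity of $\tilde\Gamma$. For $s\geq2$ at most four
edges leave the pair $\{v,S\}$ in $\Gamma'/S$, which contradicts tightness.
\end{proof}

\begin{proposition}\label{prop:prim}
Let $\Gamma$ be as above, and suppose that $\Gamma-v_0$ is connected. Then, for
all but finitely many $q$, $f_{\Gamma-v_0}$ is a $\qq(q)$-linear combination of
the functions $f_{\tilde\Gamma-v_0}$, where $\tilde\Gamma$ ranges over
reinforcements whose strips have bounded length.
\end{proposition}

\begin{proof}
Sum the values $[\tilde\Gamma^*]$ over all choices of the lengths, with a factor
$b_j$ from Theorem~\ref{thm:cut} for each strip of length $j$. Consider a face of
$\Gamma$ with $n$ corners; we have $n\geq2$ since $\Gamma$ has no loops. In
$\tilde\Gamma$ it is divided into the triangles of $n$ strips, $n$ faces at the
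corners, $n$ faces between a link and an edge of $\Gamma$, and one central face.
Let the faces of the last three kinds carry the vectors $o+y_i$, $o+u_i$, and
$o$. By (\ref{eq:strip}) and Theorem~\ref{thm:cut}, the strips and links in this
face contribute
\begin{equation}\label{eq:belt}
\prod_{i=1}^nD(y_i)N(u_i)M(u_i,u_{i+1}),\qquad u_{n+1}=u_1.
\end{equation}
Expand this using (\ref{eq:M}) and $D^2=tD$. A term survives modulo $t$ only if
each factor $M$ supplies exactly one $D(u_i)$, and these are all different. There
are two such terms, one for each direction around the cycle. So (\ref{eq:belt})
equals $2\prod_iD(y_i)D(u_i)$, plus $t$ times a combination of products of
weights $N$ and $D$.

By Lemma~\ref{lem:t}, the terms divisible by $t$ contribute nothing at $t=0$. The
main term gives all the remaining parts of a face of $\Gamma$ the same vector
$o$. The five pieces of an edge of $\Gamma$ then contribute $N^5=q^4N$. So we
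recover the integrand of $[\Gamma^*]$, multiplied by $2$ for each face and by
$q^4$ for each edge.

In both $\Gamma$ and $\tilde\Gamma$, deleting $v_0$ merges the four distinct
faces at $v_0$. Apart from a factor $q^4$, this amounts to multiplying the
integrand by three weights $D$ that equate the vectors of these faces. The
preceding computation is unaffected by these weights, and it identifies the four
faces of $\tilde\Gamma$ at $v_0$ with those of $\Gamma$. Now put $t=0$.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem~\ref{thm:main}}}]
Apply Propositions~\ref{prop:apex}, \ref{prop:planar}, and~\ref{prop:four}, and
put $t=0$. This expresses $\#X(\fq)$ as a $\qq(q)$-linear combination of
functions $f_{\Gamma_0}$, where $\Gamma_0$ is a connected loopless $4$-regular
plane graph of bandwidth $O(d+1)$. Subdivide one edge of $\Gamma_0$ twice, and
join a new vertex $v_0$ to each of the two subdividing vertices by two edges. The
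resulting graph $\Gamma$ satisfies the hypotheses of
Proposition~\ref{prop:prim}, and $f_{\Gamma-v_0}=q^2f_{\Gamma_0}$. The graphs
$\tilde\Gamma-v_0$ are planar primitive $\phi^4$ graphs by
Lemma~\ref{lem:prim}. They have bandwidth $O(d+1)$, since reinforcement by strips
of bounded length is local.

In the whole argument we have inverted only finitely many elements of $\cO$, and
these do not depend on $X$. So at $t=0$ all coefficients lie in
$\zz[q,1/\Delta]$ for one fixed $\Delta$, and the identity holds whenever
$\Delta(q)\neq0$. Clearing denominators and multiplying once more by $\Delta$
gives (\ref{eq:main}) for all $q$.
\end{proof}

\section{Some consequences and open questions.}
Theorem~\ref{thm:main} concerns linear combinations, but it also gives
information about individual graphs. Let $Y_G$ be the complement of the
hypersurface $P_G=0$ in affine space, and fix a prime $\ell$.

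\begin{corollary}\label{cor:gal}
Let $W$ be a smooth projective variety over $\qq$, and let $\sigma$ be an
irreducible constituent of the representation of
$\mathrm{Gal}(\bar\qq/\qq)$ on $H^*(W_{\bar\qq},\bar\qq_\ell)$. Then there is a
planar primitive $\phi^4$ graph $G$, of bandwidth at most $c(\dim W+2)$, such
that a Tate twist of $\sigma$ is a constituent of
$H_c^*(Y_{G,\bar\qq},\bar\qq_\ell)$.
\end{corollary}

\begin{proof}
Let $\mathbb{L}=\bar\qq_\ell(-1)$. Comparing determinants shows that no
irreducible representation is isomorphic to a nontrivial Tate twist of itself. So
the Grothendieck group of $\ell$-adic Galois representations is a free
$\zz[\mathbb{L},\mathbb{L}^{-1}]$-module, with one basis element for each
irreducible representation up to twist. Write $e(Y)$ for the alternating sum of
the compactly supported cohomology of $Y$ in this group. Apply
Theorem~\ref{thm:main} to a smooth model of $W$ over some $\zz[1/n]$. By the
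Grothendieck trace formula at almost all primes, the Chebotarev density theorem,
and the linear independence of characters,
$$ \Delta(\mathbb{L})^je(W)=\sum_ia_i(\mathbb{L})\,e(Y_{G_i}). $$
The cohomology groups of $W$ are pure of distinct weights \cite{De2}, so $\sigma$
does not cancel in $e(W)$. Hence the $\sigma$-coordinate of the left side is
nonzero, and so is that of some $e(Y_{G_i})$.
\end{proof}

Taking $\dim W\leq1$, we obtain every irreducible Artin representation, every
elliptic curve over $\qq$, and every newform of weight two from graphs of
bandwidth at most $3c$. By Deligne's construction \cite{De1}, the newforms of all
higher weights occur as well, with a bandwidth depending only on the weight.

Belkale and Brosnan \cite{BB} asked for the largest classes of graphs in which
Kontsevich's conjecture remains true. Robertson and Seymour \cite{RS} proved that
a minor-closed class of unbounded tree-width contains every planar graph. Since
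$f_G=g_{G^*}$, we see that in such a class the conjecture fails completely.

\begin{corollary}
In any minor-closed class of graphs of unbounded tree-width, the functions $f_G$
span the point counts of all schemes of finite type over $\zz$, in the sense of
{\rm(\ref{eq:main})}. The same is true of the functions $g_G$.
\end{corollary}

The factor $\Delta$ cannot be omitted, since $f_G(q)$ is divisible by $q(q-1)$
for primitive $G$ (see \cite{S1}). We have not tried to limit it to the factors
$q^n-q$ of \cite{BB}. Because $q$ divides $\Delta$, our theorem does not
determine which residues $f_G(q)$ modulo $q^3$ occur, and it is consistent with
the conjecture of \cite{BS2} that forms of weight two never appear there. It does
show that no such restriction can extend to the full counting functions. We make
no claim about the values of the Feynman integrals themselves.

Our bound on the bandwidth grows with the dimension, because the graph must carry
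all the coordinates of a point of $X$ at once. We do not know whether this is
necessary.

\medskip
\noindent\textbf{Question.} Is there a fixed $w$ such that the graphs of
tree-width at most $w$ already span the point counts of all schemes of finite
type over $\zz$?
\medskip

A negative answer would show that a minor-closed class is universal if and only
if it contains all planar graphs.

\end{document}
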